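# Formality on K3 surfaces and the formal Brauer group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaledin and Lehn conjectured that the dg algebra $\mathrm{RHom}(E,E)$ of a polystable sheaf on a K3 surface is formal. This is a theorem over $\mathbb C$. We determine this dg algebra over an arbitrary field, for K3 and abelian surfaces. It is Koszul dual to a preprojective relation in which addition is replaced by the group law of the formal Brauer group. In characteristic $p$, the Kaledin–Lehn statement holds for a surface if and only if the surface is supersingular. In finite height $h$ we list the objects for which it fails, and show that the first higher product that cannot be removed is $m_{2p^h}$. Conversely, the dg algebra of a single stable sheaf with $\dim\mathrm{Ext}^1(E,E)\ge4$ determines the formal Brauer group.

## 1. Introduction

### Previous results

Kaledin's theory of formality in families [Ka] was given foundations by Lunts [Lu] and extended to general coefficient rings by Emprin [Em]. Its original application was to singularities of moduli spaces of sheaves. Kaledin and Lehn [KL] conjectured that $\mathrm{RHom}(E,E)$ is formal for polystable sheaves on a complex projective K3 surface, and proved a special case. After work of Zhang [Zh], the conjecture was proved by Budur and Zhang [BZ]. Bandiera, Manetti and Meazzini [BMM] proved the dg Lie version for minimal surfaces of Kodaira dimension zero. Davison [Da] proved formality in general 2-Calabi–Yau categories; see also [VdB, BGV]. All these formality theorems are in characteristic zero.

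In characteristic $p$ there are negative results in related settings.

- Additive and multiplicative preprojective algebras of Dynkin quivers differ exactly at the bad primes (Shaw, Etgü–Lekili, Kaplan; see [Kap]).
- Pál and Quick [PQ] proved that the mod $p$ cochains of a closed orientable surface of genus at least two are not formal. The first obstruction has arity $2p$.
- Matsumoto [Ma] related the height of a K3 surface to the isomorphism types of its rational double points.

Both [Kap] and [PQ] use the torsion classes of Hesselholt, Rains and Schedler [Sch], and so do we. To our knowledge, the Kaledin–Lehn problem in characteristic $p$ was open.

### New results

Let $X$ be a projective K3 surface or an abelian surface over a field $k$. Let $G=\widehat{\mathrm{Br}}_X$ be its formal Brauer group [AM], a one-dimensional commutative formal group. In characteristic $p$, the surface is *supersingular* if $G$ has infinite height.

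A finite family $(E_v)_{v\in V}$ in $D^b(\mathrm{Coh}\,X)$ is a *simple collection* if
$$\mathrm{Ext}^{<0}(E_u,E_v)=0,\qquad \mathrm{Hom}(E_u,E_v)=\delta_{uv}\,k .$$
Over an algebraically closed field, the distinct stable summands of a Gieseker or Bridgeland polystable object form a simple collection. Put $E=\bigoplus E_v$.

Let $Q$ be a finite quiver and $\overline Q$ its double. In §2 we lift the group law of $G$ to operations $\oplus,\ominus$ on the arrow ideal of the completed path algebra of $\overline Q$. We define
$$w_G=\Big(\bigoplus_{a\in Q}aa^*\Big)\ominus\Big(\bigoplus_{a\in Q}a^*a\Big),\qquad \Pi_G(Q)=\widehat{k\overline Q}/(w_G).$$
For the additive group this is the completed preprojective algebra. For the multiplicative group it is the completion of the multiplicative preprojective algebra of [CBS] with parameter $1$. Let $A(w_G)$ be the minimal $A_\infty$-algebra whose products of degree one elements are the coefficients of $w_G$ (§3).

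**Theorem A.** *The Ext-quiver of a simple collection on $X$ is a double $\overline Q$, and $A(w_G)$ is a minimal model of $\mathrm{RHom}(E,E)$. In particular, the extension closure of the $E_v$ is equivalent to the category of finite-dimensional nilpotent $\Pi_G(Q)$-modules.*

Minimal models are taken to be strictly unital and linear over $k^V$. We call $\mathrm{RHom}(E,E)$ *$A_N$-formal* if it has such a model with $m_3=\dots=m_N=0$.

A connected quiver is *wild* if it is neither Dynkin nor extended Dynkin. The one-loop quiver counts as $\tilde A_0$. For a prime power $q$, call $Q$ *obstructed at $q$* if one of its components appears, with that $q$, in the following table.

| component | $q$ |
|---|---|
| wild | every prime power |
| $D_n$ or $\tilde D_n$ | powers of $2$ with $q\le n-2$ |
| $E_6$ or $\tilde E_6$ | $2,3$ |
| $E_7$ or $\tilde E_7$ | $2,3,4,8$ |
| $E_8$ or $\tilde E_8$ | $2,3,4,5,8,9$ |

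**Theorem B.** *Let $\operatorname{char}k=p>0$, and let $h$ be the height of $\widehat{\mathrm{Br}}_X$.*

1. *If $h=\infty$, or if $Q$ is not obstructed at $p^h$, then $\mathrm{RHom}(E,E)$ is formal.*
2. *Otherwise it is not formal. It is $A_{2p^h-1}$-formal but not $A_{2p^h}$-formal.*

*The same criterion for formality holds for $\bigoplus E_v^{\oplus n_v}$ with all $n_v\ge1$.*

**Theorem C.** *Let $G,G'$ be one-dimensional commutative formal groups over any field $k$, and suppose $Q$ has a wild component. Then $\Pi_G(Q)\cong\Pi_{G'}(Q')$ as $k$-algebras if and only if $\overline Q\cong\overline{Q'}$ and $G\cong G'$ over $k$.*

A single simple object has a wild quiver exactly when $\dim\mathrm{Ext}^1(E,E)\ge4$. Examples are the ideal sheaf of two points on a K3 surface and the ideal sheaf of one point on an abelian surface. Together with Lemma 3.1 below, the theorems give the following.

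**Corollary D.**

1. *Let $k$ be algebraically closed of characteristic $p$. Every polystable sheaf on $X$ has a formal endomorphism dg algebra if and only if $X$ is supersingular.*
2. *Let $E,E'$ be sheaves with endomorphism ring $k$ on K3 or abelian surfaces $X,X'$, with $\dim\mathrm{Ext}^1(E,E)=\dim\mathrm{Ext}^1(E',E')\ge4$. Then $\mathrm{RHom}(E,E)$ and $\mathrm{RHom}(E',E')$ are quasi-isomorphic dg algebras if and only if $\widehat{\mathrm{Br}}_X\cong\widehat{\mathrm{Br}}_{X'}$.*

Thus, in a family of such sheaves in characteristic $p$, the stratification by order of formality is the height stratification.

For an arithmetic example, take the ideal sheaf of two disjoint sections of the quartic $x^4+y^4=z^4+w^4$ over $\mathbb Z[1/2]$. This surface has height $1$ for $p\equiv1\pmod 4$ and is supersingular for $p\equiv3\pmod4$. So the dg algebra is formal over $\mathbb Q$ and at the primes $p\equiv3\pmod 4$, and at no other prime.

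All results concern associative dg algebras, as in the original conjecture. We make no non-formality claim for the underlying dg Lie algebras.

### Method

Mukai and Artamkin observed that obstructions to deforming a sheaf are traceless, because its determinant is unobstructed. We prove a version of this to all orders. The relation defining the noncommutative deformation ring can be chosen so that, in every representation, its eigenvalues sum to zero *in the formal Brauer group*. This condition determines the relation up to a change of variables.

Theorem A uses only standard facts about $A_\infty$-algebras. Theorem B also uses results of Lazard and Schedler, stated in §5. Theorem C uses Crawley-Boevey's flatness criterion, stated in §6.

## 2. Traces with values in a formal group

In this section $K$ is any commutative ring, and $G$ is a one-dimensional commutative formal group law over $K$.

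### 2.1. Matrices

Let $R$ be a commutative $K$-algebra with a nilpotent ideal $\mathfrak n$. Everything below extends to $\mathfrak n$-adically complete rings by taking limits.

Write $\lambda_1+_G\dots+_G\lambda_N$ as a power series in the elementary symmetric functions. For $P=1-c_1s+\dots+(-1)^Nc_Ns^N$ with $c_i\in\mathfrak n$, let $\sigma_G(P)\in\mathfrak n$ be the value of this series at $(c_1,\dots,c_N)$. It does not depend on $N\ge\deg P$, and
$$\sigma_G(PP')=\sigma_G(P)+_G\sigma_G(P').$$
For a square matrix $M$ with entries in $\mathfrak n$, define
$$\operatorname{tr}_GM=\sigma_G\big(\det(1-sM)\big).$$

The ring $R$ embeds in the splitting algebra of the characteristic polynomial of $M$, where $M$ has nilpotent eigenvalues $\lambda_i$. There we have
$$\det f(M)=\prod_i f(\lambda_i),\qquad \det(1+\phi\otimes M)=\prod_i\det(1+\lambda_i\phi)\tag{2.1}$$
for any polynomial $f$ and any square matrix $\phi$. These are universal polynomial identities, which can be checked for diagonal $M$.

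**Lemma 2.1.** *Let $M,M'$ be square matrices of the same size with entries in $\mathfrak n$.*

(a) *$\operatorname{tr}_G(MC)=\operatorname{tr}_G(CM)$ for every square matrix $C$ over $R$ of that size.*

(b) *If $M\equiv M'\bmod\mathfrak n^d$, then $\operatorname{tr}_GM-\operatorname{tr}_GM'\equiv\operatorname{tr}(M-M')\bmod\mathfrak n^{d+1}$.*

(c) *For $\gamma\in tK[[t]]$, the element $\operatorname{tr}_G\gamma(M)$ is the $G$-sum of the $\gamma(\lambda_i)$. If $\gamma:G\to G'$ is a homomorphism, then $\operatorname{tr}_{G'}\gamma(M)=\gamma(\operatorname{tr}_GM)$.*

(d) *There is a series $\Phi\in K\langle\!\langle x,y\rangle\!\rangle$, depending only on $G$, with $\Phi(x,0)=x$, $\Phi(0,y)=y$ and*
$$\operatorname{tr}_G\Phi(M,M')=\operatorname{tr}_GM+_G\operatorname{tr}_GM'.$$

*Proof.* Part (a) holds for characteristic polynomials. Part (b) holds because $\operatorname{tr}_GM$ is a power series in the entries of $M$ with linear term $\operatorname{tr}M$. Part (c) follows from (2.1).

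For (d) we use the kernel of $\sigma_G$, as in Cartier theory. For $j\ge2$ put
$$\gamma_j(t)=\sigma_G(1-s^jt),\qquad \kappa_j(t)=\frac{1-s^jt}{1-s\gamma_j(t)}\in K[s][[t]].$$
Then $\sigma_G(\kappa_j(t))=0$. By (2.1), $\sigma_G(\det\kappa_j(M))=0$ for all $M$.

We construct a convergent factorization in $K[s]\langle\!\langle x,y\rangle\!\rangle$,
$$(1-sx)(1-sy)=(1-s\Phi)\prod_\nu\kappa_{j_\nu}(f_\nu),\tag{2.2}$$
where the $f_\nu\in K\langle x,y\rangle$ are homogeneous of degrees tending to infinity. Start with $\Phi=x+y$ and the empty product.

Suppose (2.2) holds in degrees below $d$. The left side minus the right side has degree $d$ part $\sum_{j\ge1}s^jg_j$, a finite sum. Appending the factors $\kappa_j(-g_j)$ for $j\ge2$ leaves an error linear in $s$. Remove this error by changing $\Phi$ in degree $d$. By induction, all corrections vanish when $x=0$ or $y=0$.

Finally, substitute $M,M'$ in (2.2) and apply $\sigma_G\circ\det$. ∎

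Write $f\oplus g=\Phi(f,g)$ and $f\ominus g=\Phi(f,[-1]_G(g))$. Iterated sums are bracketed from the left. We do not need $\oplus$ to be associative or commutative. It preserves closed ideals, and infinite sums converge when their terms tend to zero.

### 2.2. Path algebras

Let $\Omega$ be a finite quiver with vertex set $V$, and let $F$ be its completed path algebra over $K$. We use the following notation.

- $e_v$ are the vertex idempotents, $\mathfrak m$ is the arrow ideal, and $L=\bigoplus_ve_v\mathfrak me_v$.
- $f^{[d]}$ is the part of $f$ of path length $d$.
- For $w\in L$, put $w_v=e_vwe_v$, and let $(w)$ be the closed two-sided ideal generated by $w$.

Isomorphisms of completed path algebras are required to be continuous, to fix the $e_v$, and to preserve the arrow ideals.

For $\alpha\in\mathbb N^V$, let $\rho_\alpha$ be the generic representation of dimension vector $\alpha$. It is defined over the power series ring in the matrix entries of the arrows. Let $\mathfrak n$ be the ideal generated by these entries. For $f\in\mathfrak m$ put
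$$\tau_G(f)=\big(\operatorname{tr}_G\rho_\alpha(f)\big)_\alpha .$$
Equalities and congruences between such families are meant for every $\alpha$. We call $f$ *$G$-traceless* if $\tau_G(f)=0$. Automorphisms of $F$ preserve this property.

**Lemma 2.2.** *Let $f$ be a linear combination of cycles of length $d\ge1$ whose trace vanishes in every matrix representation over $K$. Then the coefficients of $f$ sum to zero over each rotation class of cycles. Consequently $f=\sum_b[b,u_b]$, where $b$ runs over the arrows and $u_b$ is a combination of paths of length $d-1$ in the direction opposite to $b$.*

*Proof.* Write a given cycle as a power of a primitive cycle $b_1\cdots b_n$. Take a basis indexed by $\mathbb Z/n$, with the $i$-th vector at the initial vertex of $b_i$. Let an arrow $b$ act by the sum of the matrix units $\mathsf E_{i,i+1}$ over those $i$ with $b_i=b$.

A cycle of length $d$ then has trace $1$ if it is a rotation of the given cycle, and trace $0$ otherwise. This proves the first assertion. The second follows because a cycle minus its one-step rotation has the form $[b,u]$. ∎

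Now let $\Omega=\overline Q$ and $r=\sum_{a\in Q}[a,a^*]$. By Lemma 2.1, the element $w_G\in L$ of the introduction is $G$-traceless, and $w_G\equiv r\bmod\mathfrak m^3$. The next proof is the usual formal Darboux argument (compare [VdB, BGV]), with $\operatorname{tr}_G$ in place of the trace.

**Proposition 2.3.** *Let $3\le N\le\infty$. Suppose $f\in L$ satisfies $f\equiv r\bmod\mathfrak m^3$ and $\tau_G(f)\equiv0\bmod\mathfrak n^N$. Then $\varphi(w_G)\equiv f\bmod\mathfrak m^N$ for some automorphism $\varphi$ of $F$. For $N=\infty$, congruence means equality.*

*Proof.* Suppose $\varphi(w_G)\equiv f\bmod\mathfrak m^d$ with $3\le d<N$. Put $\delta=(f-\varphi(w_G))^{[d]}$. Lemma 2.1(b) gives $\operatorname{tr}\rho_\alpha(\delta)=0$ for all $\alpha$. By Lemma 2.2,
$$\delta=\sum_{a\in Q}\big([u_a,a^*]+[a,u_{a^*}]\big),$$
where now $u_b$ is parallel to $b$ and has degree $d-1$.

The automorphism $b\mapsto b+u_b$ changes $\varphi(w_G)$ by $\delta$ modulo $\mathfrak m^{d+1}$. Compose with it and continue. The compositions converge. ∎

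In particular, up to automorphism, $w_G$ does not depend on $\Phi$, on the order of the arrows, or on the orientation of $Q$.

## 3. Relations and $A_\infty$-algebras

Let $K=k$ be a field and $S=k^V$. This section recalls a standard form of Koszul duality [Ke, Seg].

For $w\in L\cap\mathfrak m^2$, let $\Gamma(w)$ be the complete dg algebra obtained from $F$ by adjoining loops $t_v$ of cohomological degree $-1$, with $dt_v=w_v$. It is the dual of the reduced bar construction of a minimal, strictly unital $A_\infty$-algebra over $S$,
$$A(w)=S\oplus\bigoplus_bk\,\xi_b\oplus\bigoplus_vk\,\eta_v,\qquad |\xi_b|=1,\quad|\eta_v|=2 .$$
With the signs of the bar construction, the product of $\xi_{b_1},\dots,\xi_{b_n}$ is $\sum_v c_v\eta_v$, where $c_v$ is the coefficient of $b_1\cdots b_n$ in $w_v$.

For degree reasons, every minimal strictly unital $S$-linear structure on this graded bimodule has this form. Strictly unital $S$-linear $A_\infty$-isomorphisms $A(w)\to A(w')$ correspond to isomorphisms $\Gamma(w')\to\Gamma(w)$.

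Call $w$ *admissible* if $w_v\notin\mathfrak m^3$ for every vertex $v$ that is not isolated.

**Lemma 3.1.** *Let $w\in F$ and $w'\in F'$ be admissible.*

(a) *If $\varphi:F'\to F$ is an isomorphism with $\varphi(w')\in(w)$, then $\varphi((w'))=(w)$ and $A(w)\cong A(w')$ over $S$. Conversely, an isomorphism over $S$ gives such a $\varphi$.*

(b) *The following are equivalent:*

- *$A(w)$ and $A(w')$ are quasi-isomorphic over $k$;*
- *$F/(w)\cong F'/(w')$ as $k$-algebras;*
- *after some identification of the vertex sets, there is a $\varphi$ as in (a).*

*Proof.* (a) The differential $\Gamma(w)^{-1}\to F$ is a continuous map of linearly compact spaces. So its image is closed and equals $(w)$.

Choose $\varphi(t_v)\in e_v\Gamma(w)^{-1}e_v$ with differential $\varphi(w'_v)$. At isolated vertices take $\varphi(t_v)=t_v$. By admissibility, the coefficient of $t_v$ in $\varphi(t_v)$ is nonzero. Hence $\varphi$ extends to an isomorphism $\Gamma(w')\to\Gamma(w)$. For the converse, restrict to degree zero.

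(b) Consider the extension closure of the indecomposable summands of the free module in the derived category of $A(w)$. It is invariant under quasi-isomorphism over $k$.

Its objects are twisted complexes with differential $\sum\xi_b\otimes x_b$, where $x$ is a finite-dimensional nilpotent representation of $\Omega$ [Ke, §7]. The Maurer–Cartan equation is $w(x)=0$. By strict unitality, the closed morphisms of degree zero are the homomorphisms of representations. There are no morphisms of degree $-1$.

So this category is the category of finite-dimensional nilpotent $F/(w)$-modules. It determines the basic pseudocompact algebra $F/(w)$ [Ga, Ch. IV]. Thus the first condition implies the second.

An isomorphism $F'/(w')\to F/(w)$ preserves Jacobson radicals. After an inner automorphism, it matches the vertex idempotents. Lift the images of the arrows to $F$. The resulting map $F'\to F$ is an isomorphism, because the relations lie in the squares of the arrow ideals. Thus the second condition implies the third. The third implies the first by (a). ∎

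The category used in (b) is unchanged if the summands are repeated. So, once a minimal model $A(w)$ of $\mathrm{RHom}(E,E)$ is known, formality for $\bigoplus E_v^{\oplus n_v}$ implies formality for $E$. The converse follows from the $S$-linear isomorphism in (a).

**Corollary 3.2.** *If $G\cong G'$, then $A(w_G)\cong A(w_{G'})$ over $S$. If $G\cong\widehat{\mathbb G}_a$, then $A(w_G)\cong A(r)$, which has no higher products.*

*Proof.* Let $\gamma=ct+\cdots$ be an isomorphism $G\to G'$. Then $\gamma(w_G)\in(w_G)$ is $G'$-traceless and has quadratic part $cr$. Rescale the arrows of $Q$, and apply Proposition 2.3 and Lemma 3.1(a). The last assertion holds because $r$ is $\widehat{\mathbb G}_a$-traceless. ∎

## 4. Proof of Theorem A

Cover $X$ by three affine open sets $U_0,U_1,U_2$, the complements of three ample divisors with empty intersection. Put $U=U_0\cap U_1\cap U_2$. Fix an isomorphism $\int:H^2(X,\mathcal O)\to k$, and regard it as a functional on $\mathcal O(U)$.

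### Step 1. The formal Brauer group

For an Artinian local $k$-algebra $(R,\mathfrak n)$ with residue field $k$, we have
$$\widehat{\mathrm{Br}}_X(R)=H^2(X,1+\mathcal O\otimes\mathfrak n)=\frac{1+\mathcal O(U)\otimes\mathfrak n}{\prod_{i<j}\big(1+\mathcal O(U_{ij})\otimes\mathfrak n\big)} .$$
Čech cohomology applies because the sheaf is filtered by coherent sheaves.

Choose $z\in\mathcal O(U)$ with $\int z=1$. Then $t\mapsto[1+zt]$ is a bijection $\mathfrak n\to\widehat{\mathrm{Br}}_X(R)$. This follows by induction over small extensions, since the connecting maps from $H^1$ vanish by smoothness of $\mathrm{Pic}_X$ (compare [AM]). Let $G$ be the group law in this coordinate.

### Step 2. The universal curved deformation

Represent each $E_v$ by a bounded complex of vector bundles. Let $B$ be the ordered Čech dg algebra of $\mathcal End^\bullet(E)$, which is a model of $\mathrm{RHom}(E,E)$.

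Explicitly, $B=\bigoplus_\sigma\varepsilon_\sigma\,\Gamma(U_\sigma,\mathcal End^\bullet E)$. Here the $\varepsilon_\sigma$ are the standard simplicial cochains of the 2-simplex, with the cup product, and signs follow the Koszul rule.

By Serre duality, $H=H^*(B)$ lies in degrees $0,1,2$, with $H^0=S$ and $H^2=\bigoplus_vk\eta_v$. Choose cocycles $\eta_v\in e_vBe_v$ normalized by
$$\int\operatorname{str}(\eta_{v,012})=1 ,$$
where $\operatorname{str}$ is the supertrace. Choose cocycles $\xi_b$ giving bases of the spaces $e_uH^1e_v$. They index the arrows $b\in e_uFe_v$ of the Ext-quiver $\Omega$.

Extend these choices to an $S$-bimodule contraction $(i,\pi,\chi)$ of $B$ onto $H$. Thus $1-i\pi=d\chi+\chi d$ and $i(e_v)=e_v$, and the usual side conditions hold.

For an $S$-bimodule $M$ and a closed ideal $J\subseteq F$, put
$$M\boxtimes J=\bigoplus_{u,v}e_uMe_v\,\widehat\otimes\,e_uJe_v .$$
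Then $B\boxtimes F$ is a dg algebra. Define $\omega\in B^1\boxtimes\mathfrak m$ and $w\in L\cap\mathfrak m^2$ by
$$\omega=\sum_b\xi_b\otimes b-\chi(\omega^2),\qquad i\pi(\omega^2)=\sum_v\eta_v\otimes w_v .$$
This recursion is the tree formula for homotopy transfer. So $A(w)$ is a minimal model of $B$ (see [Seg]).

Put $I=(w)$ and $\Theta=d\omega+\omega^2$. Since $d(\omega^2)=\Theta\omega-\omega\Theta$, we get
$$\Theta=\sum_v\eta_v\otimes w_v+\chi(\Theta\omega-\omega\Theta).$$
Iterating this equation gives
$$\Theta\in B^2\boxtimes I,\qquad \Theta\equiv\sum_v\eta_v\otimes w_v\pmod{\mathfrak m^3}.\tag{4.1}$$

### Step 3. Taking the determinant

The Čech components $\omega_i,\omega_{ij},\omega_{012}$ have internal degrees $1,0,-1$. Put $D_i=d_E+\omega_i$ and $g_{ij}=1+\omega_{ij}$. The components of $\Theta$ are
$$\Theta_i=D_i^2,\qquad\Theta_{ij}=g_{ij}D_j-D_ig_{ij},$$
$$\Theta_{012}=g_{01}g_{12}-g_{02}+D_0\omega_{012}+\omega_{012}D_2 .$$

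On $U$ put $g=g_{01}g_{12}g_{02}^{-1}$, $C=\omega_{012}g_{02}^{-1}$ and $D=D_0$. Multiply the last equation on the right by $g_{02}^{-1}$, and use $g_{02}D_2g_{02}^{-1}=D+\Theta_{02}g_{02}^{-1}$. The result is
$$g=(1-CD)(1-DC)+(\Theta_{012}-C\Theta_{02})g_{02}^{-1}-C\Theta_0C .$$
Define
$$\psi=g\,(1-DC)^{-1}(1-CD)^{-1}.$$
By (4.1),
$$\psi\in1+\mathrm{End}^0(E|_U)\boxtimes I,\qquad\psi\equiv1+\sum_v\eta_{v,012}\otimes w_v\pmod{\mathfrak m^3}.\tag{4.2}$$

Let $\rho$ be a generic representation $\rho_\alpha$ reduced modulo a power of $\mathfrak n$, and let $R$ be its Artinian coefficient ring. The rule $\phi\otimes f\mapsto\phi\otimes\rho(f)$ is multiplicative. It turns the elements above into local endomorphisms of the graded bundle $\bigoplus_vE_v\otimes R^{\alpha_v}$.

For an automorphism of degree zero, let $\operatorname{sdet}$ be the alternating product of its determinants on the graded pieces. The determinant of $\rho(1-CD)$ in degree $n$ equals that of $\rho(1-DC)$ in degree $n+1$. So their superdeterminants cancel, and
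$$\operatorname{sdet}\rho(\psi)=\operatorname{sdet}\rho(g_{01})\cdot\operatorname{sdet}\rho(g_{12})\cdot\operatorname{sdet}\rho(g_{02})^{-1}.$$
The right side is a Čech coboundary. Hence
$$[\operatorname{sdet}\rho(\psi)]=0\quad\text{in }\widehat{\mathrm{Br}}_X(R).\tag{4.3}$$

### Step 4. A $G$-traceless relation

Call $1+\phi\otimes f$ an *elementary factor* if $\phi\in\mathrm{Hom}^0(E_v|_U,E_u|_U)$ and $f\in e_uIe_v$ for some $u,v$. An element of $1+\mathrm{End}^0(E|_U)\boxtimes(I\cap\mathfrak m^d)$ agrees modulo $I\cap\mathfrak m^{d+1}$ with a finite product of elementary factors having $f\in I\cap\mathfrak m^d$.

By (4.2), there is therefore a convergent factorization into elementary factors,
$$\psi=\prod_\nu(1+\phi_\nu\otimes f_\nu).$$
We can take the first factors to be $1+\eta_{v,012}\otimes w_v$ for $v\in V$, and all later $f_\nu$ to lie in $\mathfrak m^3$.

A factor with $u\ne v$ is block unipotent, so its superdeterminant is $1$.

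For a factor with $u=v$, let $\gamma_\nu(t)\in tk[[t]]$ be the coordinate of the class $[\operatorname{sdet}(1+t\phi_\nu)]$ in the formal Brauer group. Its linear coefficient is $\int\operatorname{str}\phi_\nu$.

Pass to the splitting algebra of the characteristic polynomial of $\rho(f_\nu)$. It contains $R$ and is again Artinian local with residue field $k$. By (2.1),
$$\operatorname{sdet}\big(1+\phi_\nu\otimes\rho(f_\nu)\big)=\prod_i\operatorname{sdet}(1+\lambda_i\phi_\nu).$$
The class of this product is the $G$-sum of the $\gamma_\nu(\lambda_i)$, which is $\operatorname{tr}_G\rho(\gamma_\nu(f_\nu))$.

Now form the $\oplus$-sum over the factors with $u=v$:
$$w'=\bigoplus_\nu\gamma_\nu(f_\nu)\in I\cap L .$$
By Lemma 2.1(d) and (4.3), $\operatorname{tr}_G\rho(w')=0$. As $\rho$ was arbitrary, $w'$ is $G$-traceless. The normalization of the $\eta_v$ gives $w'\equiv w\bmod\mathfrak m^3$.

### Step 5. Conclusion

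The coefficients of $w^{[2]}$ are those of the Serre pairing on $H^1$, which is nondegenerate. By Lemma 2.1(b) applied to $w'$, the element $w^{[2]}$ has trace zero in all representations. Lemma 2.2 then shows that the pairing is alternating, even in characteristic $2$.

Choose symplectic bases of the spaces $e_vH^1e_v$. For $u\neq v$, choose dual bases of $e_uH^1e_v$ and $e_vH^1e_u$. This identifies $\Omega$ with a double $\overline Q$ and $w^{[2]}$ with $r$.

Proposition 2.3 gives an automorphism $\varphi$ with $\varphi(w_G)=w'\in(w)$. By Lemma 3.1(a), $A(w)\cong A(w_G)$. By Corollary 3.2, the choice of coordinate on $G$ is irrelevant. The extension closure was identified in the proof of Lemma 3.1(b). This proves Theorem A. ∎

In characteristic zero $G\cong\widehat{\mathbb G}_a$, so Corollary 3.2 recovers the theorem of Budur and Zhang.

## 5. Proof of Theorem B

Let $\operatorname{char}k=p$. We use the following results of Lazard [La].

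- A formal group of infinite height over $k$ is isomorphic to $\widehat{\mathbb G}_a$.
- In finite height $h$, with $q=p^h$, there is a coordinate in which
$$G(x,y)\equiv x+y+c\,\frac{(x+y)^q-x^q-y^q}{p}\pmod{\text{degree }q+1},\qquad c\neq0 .\tag{5.1}$$
- A law that is additive in degrees below $q$ lifts along any surjection of rings to a law with the same property.

The first fact, Theorem A and Corollary 3.2 settle the case $h=\infty$. From now on assume (5.1).

### 5.1. The classes $r^{(q)}$

Let $\Lambda=HH_0(\mathbb Z\overline Q/(r))$, graded by path length. The class of $r^q$ in the free abelian group on rotation classes of cycles is divisible by $p$. Choose an integral combination of cycles $r^{(q)}$, of degree $2q$, with $p\,r^{(q)}\equiv r^q$ modulo commutators.

We use two theorems of Schedler.

**(S1)** [Sch, Theorem 1.1.4]. If $Q$ is wild, the classes $r^{(p^\ell)}$, $\ell\ge1$, are nonzero and generate the $p$-torsion of $\Lambda$. There are no elements of order $p^2$.

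**(S2)** [Sch, Theorem 13.1.1]. If $Q$ is Dynkin, the torsion of $\Lambda$ is as follows. For an extended Dynkin quiver it is the same as for the corresponding Dynkin quiver.

| type | degrees with $\mathbb Z/2$ | with $\mathbb Z/3$ | with $\mathbb Z/5$ |
|---|---|---|---|
| $A_n$ | none | none | none |
| $D_n$ | positive multiples of $4$ up to $2(n-2)$ | none | none |
| $E_6$ | $4$ | $6$ | none |
| $E_7$ | $4,8,16$ | $6$ | none |
| $E_8$ | $4,8,16,28$ | $6,18$ | $10$ |

**Lemma 5.1.** *If $Q$ is not obstructed at $q$, then $\Lambda$ has no $p$-torsion in degrees $\ge2q$. If $Q$ is obstructed at $q$, then $r^{(q)}\neq0$ in $\Lambda\otimes\mathbb F_p$.*

*Proof.* The first assertion follows from (S2). The second follows from (S1) if $Q$ has a wild component. We check the remaining cases directly.

Deleting vertices carries $r^{(q)}$ to the corresponding class of the subquiver. So we may assume that $Q$ is Dynkin, and the case $(E_8,8)$ follows from $(E_7,8)$. Then $Q$ is a star whose arms have $l_1-1,\ l_2-1,\ l_3-1$ edges. Here $(l_1,l_2,l_3)$ is $(2,2,n-2)$ for $D_n$ and $(2,3,n-3)$ for $E_n$. Orient the arms outwards.

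Assign to each cycle a cyclic word in $x,y,z$. A maximal run of $2j$ steps in the first, second or third arm becomes $x^j$, $y^j$ or $z^j$. Cycles contained in one arm are sent to zero. Then substitute $z=-x-y$.

Let $\theta$ be an $\mathbb F_p$-valued linear functional on cyclic words of length $q$ in $x,y$. Suppose that it kills $x^q$, $y^q$ and the ideal $(x^2,\ y^{l_2},\ (x+y)^{l_3})$. It then also kills $z^q$, because a cyclic word involving both letters has a number of distinct rotations divisible by $p$.

Such a $\theta$ defines a functional on $\Lambda_{2q}$, for the following reasons.

- At an inner vertex of an arm, the two terms of the relation give the same word.
- At the end of arm $i$, the relation forces a run with $j\ge l_i$.
- At the centre, the relation becomes $x+y+z$.

The image of $r^{(q)}$ is $\big((x+y+z)^q-x^q-y^q-z^q\big)/p$ with $z=-x-y$. So $\theta(r^{(q)})$ is, up to sign, the sum of the values of $\theta$ on the cyclic words of minimal period $p$. For $p=2,3,5$, the only such word avoiding $x^2$ and $y^3$ is, respectively,
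$$(xy)^{q/2},\qquad(xy^2)^{q/3},\qquad(xyxy^2)^{q/5}.$$
If $q\le l_3$, take $\theta$ to be the indicator function of this word.

There remain $(E_7,8)$ and $(E_8,9)$, where $q-l_3=4$. We need $\theta(u(x+y)^{l_3})=0$ for each word $u$ of length $4$. The next table lists all cyclic words of lengths $8$ and $9$ that avoid $x^2$ and $y^3$. It gives the number of their distinct rotations beginning with $u$, and a choice of $\theta$.

| word | $xyxy$ | $yxyx$ | $xyyx$ | $yyxy$ | $yxyy$ | $\theta$ |
|---|---|---|---|---|---|---|
| $(xy)^4$ | 1 | 1 | 0 | 0 | 0 | $1$ |
| $xy(xy^2)^2$ | 1 | 1 | 2 | 2 | 2 | $1$ |
| $(xy^2)^3$ | 0 | 0 | 1 | 1 | 1 | $1$ |
| $(xy)^3xy^2$ | 3 | 3 | 1 | 1 | 1 | $-1$ |

The first two rows, weighted by $\theta$, sum to zero modulo $2$. The last two sum to zero modulo $3$. In both cases $\theta(r^{(q)})\neq0$. ∎

### 5.2. The first obstruction

Let $f\in L$ with $f\equiv r\bmod\mathfrak m^3$. By (5.1), the $G$-sum of variables $\lambda_i$ is
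$$\sum\lambda_i+c\,\frac{(\sum\lambda_i)^q-\sum\lambda_i^q}{p}+(\text{terms of degree}>q).$$
A homogeneous symmetric function of degree $j$ in the eigenvalues of $\rho_\alpha(f)$ lies in $\mathfrak n^{2j}$. Its part of degree $2j$ is the same function of $\rho_\alpha(r)$. Over $\mathbb Z$ we have $\operatorname{tr}\rho_\alpha(r)=0$ and $\operatorname{tr}\rho_\alpha(r^q)=p\operatorname{tr}\rho_\alpha(r^{(q)})$. Therefore
$$\operatorname{tr}_G\rho_\alpha(f)\equiv\operatorname{tr}\rho_\alpha\big(f-c\,r^{(q)}\big)\pmod{\mathfrak n^{2q+1}}.\tag{5.2}$$

Apply Proposition 2.3 to $f=r+c\,r^{(q)}$. After an automorphism we obtain
$$w_G\equiv r+c\,r^{(q)}\pmod{\mathfrak m^{2q+1}}.$$
So $A(w_G)$ is always $A_{2q-1}$-formal. The next product is dual to $c\,r^{(q)}$. Here $-c$ is the leading coefficient of $[p]_G$, that is, the $h$-th Hasse invariant.

Suppose that $A(w_G)$ is $A_{2q}$-formal. By Lemma 3.1(a), there are an automorphism $\varphi$ and a relation $w'$ with $\varphi((w'))=(w_G)$, such that $w'$ has no terms of degrees $3,\dots,2q$. Absorb the linear part of $\varphi$ into $w'$, and rescale the $w'_v$. We may then assume that $\varphi$ has identity linear part and that $w'\equiv r\bmod\mathfrak m^{2q+1}$.

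The element $f=\varphi^{-1}(w_G)$ is $G$-traceless, has quadratic part $r$, and lies in $(r)+\mathfrak m^{2q+1}$. In particular $f^{[2q]}\in(r)$. By (5.2) and Lemma 2.2, $f^{[2q]}-c\,r^{(q)}$ is a sum of commutators. Hence $r^{(q)}=0$ in $\Lambda\otimes k$.

By Lemma 5.1, this is impossible if $Q$ is obstructed at $q$. By Lemma 3.1(b), formality over $k$ implies $A_N$-formality for all $N$. This proves part 2 of Theorem B.

### 5.3. The unobstructed case

Suppose that $\Lambda$ has no $p$-torsion in degrees $\ge2q$. Choose a surjection $K\to k$ from a polynomial ring over $\mathbb Z_{(p)}$, possibly in infinitely many variables. Lift $G$ to a law $\tilde G$ over $K$ that is additive in degrees below $q$. We construct a $\tilde G$-traceless element of $(r)\cap L$ with quadratic part $r$.

Suppose $f\in(r)\cap L$ has quadratic part $r$ and satisfies $\tau_{\tilde G}(f)\equiv0\bmod\mathfrak n^d$, where $d\ge2q$. For $d=2q$ we can take $f=r$.

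By Proposition 2.3, $f\equiv\varphi(w_{\tilde G})\bmod\mathfrak m^d$ for some $\varphi$. Put $\delta=(f-\varphi(w_{\tilde G}))^{[d]}$. Lemma 2.1(b) gives
$$\operatorname{tr}_{\tilde G}\rho_\alpha(f)\equiv\operatorname{tr}\rho_\alpha(\delta)\pmod{\mathfrak n^{d+1}}.$$

Let $\ell$ be the logarithm of $\tilde G$ over $K\otimes\mathbb Q$. By Lemma 2.1(c),
$$\ell\big(\operatorname{tr}_{\tilde G}\rho_\alpha(f)\big)=\operatorname{tr}\rho_\alpha(\ell(f)).$$
Compare the parts of degree $d$ and apply Lemma 2.2. This shows that $\delta\equiv\ell(f)^{[d]}$ modulo commutators. Since $\ell(f)\in(r)$, the class of $\delta$ vanishes in $\Lambda_d\otimes K\otimes\mathbb Q$.

The group $\Lambda_d\otimes K$ is torsion-free, so the class of $\delta$ already vanishes there. Thus $\delta$ is congruent modulo commutators to some $\delta'\in(r)\cap L$ of degree $d$. Lemma 2.1(b) gives $\tau_{\tilde G}(f-\delta')\equiv0\bmod\mathfrak n^{d+1}$.

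Pass to the limit and reduce to $k$. We obtain a $G$-traceless $f\in(r)\cap L$ with quadratic part $r$. Proposition 2.3 and Lemma 3.1(a) give $A(w_G)\cong A(r)$. This proves part 1. Multiplicities were treated after Lemma 3.1. ∎

## 6. Proof of Theorem C

The "if" direction is Corollary 3.2. For the converse we use that, for wild quivers, the moment map satisfies no constraint other than having trace zero.

Until §6.3, $Q$ is connected and wild, and representations are taken over $\bar k$.

### 6.1. Flat moment maps

Let $\mathfrak g_\alpha=\bigoplus_v\mathfrak{gl}(\alpha_v)$, and let $\mathfrak g^0_\alpha$ be the kernel of the total trace. Evaluating $r$ defines the moment map
$$\mu:\mathrm{Rep}(\overline Q,\alpha)\to\mathfrak g_\alpha^0 .$$
Let $\mathsf A$ be the adjacency matrix of $\overline Q$. Put $(\alpha,\beta)=\alpha^{T}(2-\mathsf A)\beta$ and $\mathsf p(\alpha)=1-\tfrac12(\alpha,\alpha)$.

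Crawley-Boevey [CB, Theorem 1.1] proves the following over any algebraically closed field: $\mu$ is flat if and only if $\mathsf p(\alpha)\ge\sum_i\mathsf p(\beta_i)$ for every decomposition $\alpha=\sum_i\beta_i$ into nonzero elements of $\mathbb N^V$.

**Lemma 6.1.** *There are dimension vectors $\alpha$, with all entries arbitrarily large, for which $\mu$ is flat.*

*Proof.* Since $Q$ is wild, the Perron eigenvalue of $\mathsf A$ exceeds $2$. Approximate the Perron eigenvector by a rational vector and rescale. This gives arbitrarily large $\alpha$ with $\alpha_v\ge2$ and $(\alpha,\epsilon_v)\le-4$ for each coordinate vector $\epsilon_v$.

Let $0\le\beta\le\alpha$ with $\beta\neq0,\alpha$, and put $x_v=\beta_v/\alpha_v$. Expanding gives the standard identity
$$(\beta,\alpha-\beta)=\sum_v(\alpha,\epsilon_v)\,\alpha_vx_v(1-x_v)-\sum_{(a:u\to v)\in Q}\alpha_u\alpha_v(x_u-x_v)^2 .$$
If $0<x_v<1$ for some $v$, then $\alpha_vx_v(1-x_v)\ge\frac12$. Otherwise, by connectedness, some arrow joins a vertex with $x=0$ to one with $x=1$. In both cases $(\beta,\alpha-\beta)\le-2$.

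So a decomposition into $m\ge2$ parts satisfies
$$\mathsf p(\alpha)-\sum_i\mathsf p(\beta_i)=1-m-\tfrac12\sum_i(\beta_i,\alpha-\beta_i)\ge1 .\qquad∎$$

For such $\alpha$, let $\mathcal O$ be the coordinate ring of $\mathrm{Rep}(\overline Q,\alpha)$, and let $J$ be the ideal generated by the coordinates of $\mu$. Flatness gives $\operatorname{gr}_J\mathcal O=(\mathcal O/J)\otimes\bar k[\mathfrak g^0_\alpha]$. We use this in the following form.

$(*)$ *If a polynomial function of $(x,M)\in\mathrm{Rep}(\overline Q,\alpha)\times\mathfrak g^0_\alpha$ vanishes whenever $M=\mu(x)$, then its lowest homogeneous component in $M$ vanishes on $\mu^{-1}(0)\times\mathfrak g_\alpha^0$.*

### 6.2. Trace identities

Let $P$ be the path algebra over $k$ of $\overline Q$ with an extra loop $t_v$ at each vertex. Give the arrows of $\overline Q$ degree $1$ and the $t_v$ degree $2$. Put $t=\sum t_v$. Let $T$ and $N$ be the ideals generated by $t$ and by $r-t$, and put
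$$W=[P,T]+TN+NT .$$
An element $f\in P$ can be evaluated at $(x,M)\in\mathrm{Rep}(\overline Q,\alpha)\times\mathfrak g_\alpha$, with $t$ acting by $M$. If $f\in W$, then $\operatorname{tr}f(x,\mu(x))=0$.

**Lemma 6.2.** *Let $f\in T$ be homogeneous of degree $d$. Let $\Delta$ be a homogeneous symmetric function over $k$ of degree $d/2$, with $\Delta=0$ if $d$ is odd. Evaluate $\Delta$ on matrices through their eigenvalues. Suppose that*
$$\operatorname{tr}f(x,\mu(x))+\Delta(\mu(x))=0\quad\text{for all }\alpha\text{ and }x.$$
*If $d$ is odd, then $f\in W$. If $d=2n$, there is $c\in k$ such that $f\in ct^n+W$ and*
$$\Delta(\lambda)+c\sum_i\lambda_i^n=0\quad\text{whenever}\quad\sum_i\lambda_i=0 .$$

*Proof.* We may change $f$ by elements of $W$ of degree $d$. Let $j\ge1$ be the least number of letters $t_v$ in a monomial of $f$. Let $f_j$ be the part of $f$ with exactly $j$ such letters. We show that if $2j<d$, then $j$ can be increased.

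By $(*)$, $\operatorname{tr}f_j(x,M)=0$ on $\mu^{-1}(0)\times\mathfrak g_\alpha^0$ for each $\alpha$ as in Lemma 6.1.

We claim that the same holds for every dimension vector, every $x\in\mu^{-1}(0)$, and every $M$, without the trace condition. Add to $x$ a nonzero space on which all arrows act by zero, so as to reach a dimension vector as in Lemma 6.1. Extend $M$ over that space so that the total trace vanishes. The new summand contributes nothing, because every monomial of $f_j$ contains an arrow of $\overline Q$. This proves the claim.

Let $\Pi=k\overline Q/(r)$. Choose a basis of $\Pi/\Pi_{>d}$ consisting of paths $\beta$, including the trivial paths. Modulo $[P,T]$ and the ideal generated by $r$, we can write $f_j$ as a combination $g$ of cycles
$$\beta_1t\,\beta_2t\cdots\beta_jt .$$
Regard these as cycles of length $j$ in an auxiliary quiver whose arrows are the basis paths $\beta$.

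Let $(Y,y_\beta)$ be any finite-dimensional representation of the auxiliary quiver. Let $x$ be the $\Pi$-module $(\Pi/\Pi_{>d})\otimes_SY$, and define
$$M(\beta\otimes y)=1\otimes y_\beta(y).$$
The operator $M\beta$ has image in $1\otimes Y$ and acts there as $y_\beta$. Hence
$$\operatorname{tr}(\beta_1M\cdots\beta_jM)=\operatorname{tr}(y_{\beta_1}\cdots y_{\beta_j}).$$
By the claim, $g$ has trace zero in every representation of the auxiliary quiver. By Lemma 2.2, $g\in[P,T]$.

Thus, modulo $[P,T]$, the element $f_j$ is a combination of terms $uru'$ containing $j$ letters $t_v$. Since $j\ge1$, we have $uru'\equiv utu'$ modulo $TN+NT$. This increases $j$.

Repeating the process, we reach $f=0$ if $d$ is odd, and $f=\sum_vc_vt_v^n$ if $d=2n$. In the second case, $(*)$ at $x=0$ gives
$$\sum_vc_v\operatorname{tr}M_v^n+\Delta(M)=0\qquad(M\in\mathfrak g_\alpha^0).$$
Take $M$ diagonal, with one entry $1$, one entry $-1$, and zeros elsewhere. Moving the entry $1$ between vertices shows that all the $c_v$ are equal. Taking arbitrary diagonal $M$ of trace zero gives the last assertion. ∎

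### 6.3. Recovering the group law

Suppose $\Pi_G(Q)\cong\Pi_{G'}(Q')$. By Lemma 3.1(b), the doubled quivers are isomorphic, and there is an isomorphism $\varphi$ of completed path algebras with $\varphi(w_{G'})\in(w_G)$. Restrict to a wild component. It suffices to prove the following.

**Proposition 6.3.** *Let $Q$ be connected and wild. Let $w\in L$ be $G$-traceless, with $w\equiv r\bmod\mathfrak m^3$. If $(w)$ contains a $G'$-traceless element with nonzero quadratic part, then $G\cong G'$.*

*Proof.* Let $\widehat T\subset\widehat P$ be the completions. Let $\mathrm{ev}:\widehat P\to F$ send $t_v$ to $w_v$, so that $\mathrm{ev}(\widehat T)=(w)$. In this proof $\oplus$ and $\ominus$ refer to $G'$.

For each $d\ge2$ we construct $\gamma\in\lambda k[[\lambda]]$ and $f\in\widehat T$ with three properties:

1. $f$ has no terms of degree below $d$;
2. $\gamma(x+_Gy)$ and $\gamma(x)+_{G'}\gamma(y)$ agree in degrees below $n=\lceil d/2\rceil$;
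3. $\tau_{G'}(\gamma(w))+_{G'}\tau_{G'}(\mathrm{ev}f)=0$.

For $d=2$, take $\gamma=0$ and let $f$ be a lift of the given element.

Suppose $(\gamma,f)$ is given at stage $d$. By property 2,
$$\sum\nolimits_{G'}\gamma(\lambda_i)-\gamma\Big(\sum\nolimits_G\lambda_i\Big)=\Delta_\gamma(\lambda)+(\text{terms of degree}>n),$$
where $\Delta_\gamma$ is a homogeneous symmetric function of degree $n$. Since $w$ is $G$-traceless,
$$\operatorname{tr}_{G'}\rho_\alpha(\gamma(w))\equiv\Delta_\gamma(\rho_\alpha(r))\pmod{\mathfrak n^{2n+1}}.$$
So the degree $d$ part of property 3 is the hypothesis of Lemma 6.2 for $f^{[d]}$. Here $\Delta=\Delta_\gamma$ if $d$ is even, and $\Delta=0$ if $d$ is odd. The lemma gives a homogeneous decomposition
$$f^{[d]}=ct^n+\sum_i[u_i,u_i']+z,\qquad u_i\in P,\quad u_i'\in T,\quad z\in TN+NT,$$
with $c=0$ if $d$ is odd.

In an expression for $z$, replace the factors $r-t$ by $w-t$. This gives $z'\in\widehat T$ with $\mathrm{ev}z'=0$, and $z'$ agrees with $z$ in degrees $\le d$. Define
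$$f_{\rm new}=(f-z')\ominus ct^n\ominus u_1u_1'\oplus u_1'u_1\ominus u_2u_2'\oplus u_2'u_2\cdots,$$
$$\gamma_{\rm new}(\lambda)=\gamma(\lambda)+_{G'}c\lambda^n .$$
Then $f_{\rm new}$ has no terms of degree $\le d$. Property 3 is preserved, by parts (a), (c) and (d) of Lemma 2.1.

If $d$ is odd, property 2 is unchanged. If $d=2n$, the new defect in degree $n$ is
$$\Delta'=\Delta_\gamma+c\sum\lambda_i^n-c\Big(\sum\lambda_i\Big)^n .$$
By Lemma 6.2, it vanishes whenever $\sum\lambda_i=0$. Associativity of the two group laws gives
$$\Delta'(\lambda_1,\lambda_2,\lambda_3)=\Delta'(\lambda_1,\lambda_2)+\Delta'(\lambda_1+\lambda_2,\lambda_3).$$
Setting $\lambda_3=-\lambda_1-\lambda_2$ gives $\Delta'(\lambda_1,\lambda_2)=0$. So property 2 holds at stage $d+1$.

The series $\gamma$ converge to a homomorphism $G\to G'$. Its linear coefficient is the constant $c$ found at stage $d=2$, for which the quadratic part of the given element is $cr$. Hence $c\ne0$, and the homomorphism is an isomorphism. ∎

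This completes the proof of Theorem C.

## References

[AM] M. Artin, B. Mazur, *Formal groups arising from algebraic varieties*, Ann. Sci. École Norm. Sup. 10 (1977).

[BGV] R. Bocklandt, F. Galluzzi, F. Vaccarino, *The Nori–Hilbert scheme is not smooth for 2-Calabi–Yau algebras*, J. Noncommut. Geom. 10 (2016).

[BMM] R. Bandiera, M. Manetti, F. Meazzini, *Formality conjecture for minimal surfaces of Kodaira dimension 0*, Compos. Math. 157 (2021).

[BZ] N. Budur, Z. Zhang, *Formality conjecture for K3 surfaces*, Compos. Math. 155 (2019).

[CB] W. Crawley-Boevey, *Geometry of the moment map for representations of quivers*, Compos. Math. 126 (2001).

[CBS] W. Crawley-Boevey, P. Shaw, *Multiplicative preprojective algebras, middle convolution and the Deligne–Simpson problem*, Adv. Math. 201 (2006).

[Da] B. Davison, *Purity and 2-Calabi–Yau categories*, Invent. Math. 238 (2024).

[Em] C. Emprin, *Kaledin classes and formality criteria*, arXiv:2404.17529.

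[Ga] P. Gabriel, *Des catégories abéliennes*, Bull. Soc. Math. France 90 (1962).

[Ka] D. Kaledin, *Some remarks on formality in families*, Mosc. Math. J. 7 (2007).

[Kap] D. Kaplan, *Multiplicative preprojective algebras of Dynkin quivers*, arXiv:2104.08362.

[Ke] B. Keller, *Introduction to A-infinity algebras and modules*, Homology Homotopy Appl. 3 (2001).

[KL] D. Kaledin, M. Lehn, *Local structure of hyperkähler singularities in O'Grady's examples*, Mosc. Math. J. 7 (2007).

[La] M. Lazard, *Sur les groupes de Lie formels à un paramètre*, Bull. Soc. Math. France 83 (1955).

[Lu] V. Lunts, *Formality of DG algebras (after Kaledin)*, J. Algebra 323 (2010).

[Ma] Y. Matsumoto, *Inseparable maps on $W_n$-valued local cohomology groups of non-taut rational double point singularities and the height of K3 surfaces*, arXiv:1907.04686.

[PQ] A. Pál, G. Quick, *On the completed group algebra and formality for pro-$p$ groups*, arXiv:2612.15091.

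[Sch] T. Schedler, *Zeroth Hochschild homology of preprojective algebras over the integers*, Adv. Math. 299 (2016).

[Seg] E. Segal, *The $A_\infty$ deformation theory of a point and the derived categories of local Calabi–Yaus*, J. Algebra 320 (2008).

[VdB] M. Van den Bergh, *Calabi–Yau algebras and superpotentials*, Selecta Math. 21 (2015).

[Zh] Z. Zhang, *A note on formality and singularities of moduli spaces*, Mosc. Math. J. 12 (2012).
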